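\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\AA{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}}
\def\Sph{{\mathbb S}}
\def\Ll{{\mathcal L}}
\def\Kk{{\mathcal K}}
\def\Pp{{\mathcal P}}
\def\Oo{{\mathcal O}}
\def\Aa{{\mathfrak A}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\GW{\operatorname{GW}}
\def\SH{\operatorname{SH}}
\def\Pic{\operatorname{Pic}}
\def\Spec{\operatorname{Spec}}
\def\Ker{\operatorname{Ker}}
\def\Tr{\operatorname{Tr}}
\def\thom{\operatorname{th}}
\def\Map{\operatorname{Map}}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title{Projective modules over tame rings of invariants}
\author{Claude}
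\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $G$ act on a commutative ring $S$ in which $|G|$ is
invertible. A projective $S^G[t]$-module is extended from $S^G$ as soon as it
becomes extended over $S[t]$. Consequently, the Quillen--Suslin theorem holds
for nonmodular rings of invariants in every characteristic and over
$\ZZ[1/|G|]$, and for the invariants of every linearly reductive group in
positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Does the Quillen--Suslin theorem survive the passage to the invariants of a
finite linear group? The problem goes back to the work of Anderson \cite{An}
and Kang \cite{Ka}, who treated two variables and modules of rank one,
respectively; see also \cite[Ch.~VIII]{La} and \cite[\S1]{Lo}. For
diagonalizable groups the answer is positive by Gubeladze's theorem on monoid
rings \cite{Gu}. For general groups the published results that we know of
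concern stable freeness (see \cite{Ho}), which in characteristic zero can be
read off from \cite{CHWW} and \cite{DB}. They do not reach modules whose rank
is small compared with the number of variables. We give a positive answer for
all groups of invertible order. It holds in positive and mixed
characteristic, with no condition relating the characteristic to the rank or
to the dimension.

In fact neither linearity nor regularity plays a role. Let a finite group $G$
act on \emph{any} commutative ring $S$ with $|G|\in S^*$. By Theorem
\ref{main} below, a projective $S^G[t_1,\ldots,t_n]$-module is extended from
$S^G$ if and only if its scalar extension to $S[t_1,\ldots,t_n]$ is extended
from $S$. This gives the Bass--Quillen property for tame quotient
singularities. It also shows that, over a field of characteristic $p>0$, all
vector bundles on $V/\!/H$ are trivial for every representation $V$ of every
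linearly reductive group scheme $H$ (Corollary \ref{free}).

No formal transfer argument is available. The ring $S$ is rarely flat over
$S^G$, and the analogue for $K_1$ is false: a complex affine variety with
quotient singularities is $K_1$-regular only if it is smooth \cite{SS}.
Instead we average over $G$ one stratum at a time. A Mayer--Vietoris sequence
places the obstructions on smooth schemes, where motivic homotopy theory
applies. To average there we must divide by $|G|$ in unstable Nil groups. For
stable Nil groups this is possible because they are modules over Witt vectors
\cite{W}. We prove an unstable substitute by a rigidity argument.

We use the following conventions. Rings are commutative and projective modules
are finitely generated. An $A[t]$-module is {\it extended} if it is obtained
from an $A$-module by scalar extension. When an element $a\in A$ is given,
$A_a=A[1/a]$, $A^h$ is the henselization along $aA$, and $A^h_a=(A^h)_a$. A
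group is {\it $m$-local} if it is nilpotent and $x\mapsto x^m$ is bijective on
it. An $m$-divisible nilpotent group without $m$-torsion is $m$-local. The
class of $m$-local groups is closed under kernels and images of homomorphisms
within the class, centers, quotients by $m$-local normal subgroups, and central
extensions \cite[Ch.~I]{HMR}. By induction on the nilpotency class,
$H^1(G,\Gamma)$ is trivial when $|G|=m$ and $\Gamma$ is $m$-local. Hence taking
$G$-invariants preserves exact sequences of $m$-local groups.

\section{Basic patching}

We need two theorems of Quillen \cite{Q}. A projective $A[t]$-module is
extended if this is so over all local rings of $A$. For any ring $B$, the
restriction to $\AA^1_B$ of a vector bundle on $\PP^1_B$ is extended. We use
the second theorem to compare two fibers of a bundle, as is done in work on the
Grothendieck--Serre conjecture (see \cite{CF}).

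\begin{lemma}\label{etale}
Let $A\to A'$ be faithfully flat and ind-\'etale. A projective $A[t]$-module
$P$ is extended if $P\otimes_AA'$ is extended.
\end{lemma}

\begin{proof}
We may assume that $A$ is local and then that $A'=(A[z]/f)_g$ is standard
\'etale, with $f$ monic. Suppose first that $f(0)\in A^*$.

Write $P$ as the image of an idempotent matrix $e(t)$. For an element $x$ of an
$A$-algebra let $P(x)$ be the image of $e(x)$. Over $A'[x,y]$ there is an
isomorphism $P(x)\to P(x+y)$ which is the identity at $y=0$. So there are
matrices $U,U'$ over $A'[x,y]$, both equal to $e(x)$ at $y=0$, with
$U'e(x+y)U=e(x)$. Let $d$ bound their degrees in $y$ and put
$n=2d+\deg e+1$. As $A'$ is \'etale, $(A[z]/f^n)_g$ is an $A'$-algebra. Thus
such matrices exist over this ring too, \emph{with the same bound $d$}. For all
large $M$ the substitution $y\mapsto g^My$ clears the denominators and makes
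the identity valid over $A[z]/f^n$. Lifting, we obtain matrices $U,U',W$ over
$A[z,x,y]$ with
\begin{equation}\label{approx}
e(x)\,U'\,e(x+g^My)\,U\,e(x)=e(x)+f^nW,\qquad\deg_yW<n.
\end{equation}

Over the residue field of $A$ write $f=f_1f_2$, where $f_1$ is prime to $g$ and
$f_2$ divides $g^M$. Faithful flatness gives $\deg f_1>0$, and $f_2$ is a
multiple of $g^M$ modulo $f$. Therefore $f_2$ lifts to a polynomial
$h=g^Mh_1+fh_2\in A[z]$ with $\deg h<\deg f$. Since $h(0)$ is a unit, we can
rescale so that $h(0)=f(0)$. The function $\tau=th/f$ is regular on
$\PP^1_{A[t]}\setminus\{f=0\}$, and $\tau(0)=t$, $\tau(\infty)=0$.

Substitute $x=th_2$ and $y=th_1/f$ in \eqref{approx}. Then $x+g^My=\tau$, and
the right side becomes $e(x)+fW_1$ with $W_1$ a matrix over $A[t,z]$. Hence
$e(\tau)Ue(x):P(x)\to P(\tau)$ is split injective, and so bijective, wherever
$f\det(1+fW_1)$ is invertible. The open set $\det(1+fW_1)\ne0$ contains
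$\{f=0\}$. By gluing, $P(\tau)$ extends to a vector bundle on $\PP^1_{A[t]}$.
Its restriction to the affine line $z\ne1$ is extended. So its fibers $P(t)$
and $P(0)$ at $z=0$ and $z=\infty$ are isomorphic.

A translation of $z$ reduces the general case to this one, unless the residue
field is finite and $f$ vanishes on all of it. In that event put
$A_1=A[z]/f_0$, where $f_0$ is monic and has irreducible reduction of large
degree. What we have proved applies first to $A_1\to A_1\otimes_AA'$ and then
to $A\to A_1$.
\end{proof}

Fix $r\geq2$. Elementary matrices behave badly for $r=2$, so we work with a
larger subgroup. Call a matrix in $\SL_r(A)$ {\it liftable} if it is the image
of a matrix in $\SL_r(\ZZ[X_1,\ldots,X_n])$ under a ring homomorphism, for some
$n$. Such matrices form a subgroup $\Ll(A)$ containing the elementary ones. The
functor $\Ll$ preserves filtered colimits and surjections. If $I$ lies in the
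Jacobson radical of $A$, then $\SL_r(A)\to\SL_r(A/I)$ is onto and its kernel
consists of products of elementary matrices. In that case
\begin{equation}\label{rad}
\text{a matrix is liftable if and only if it is liftable modulo $I$.}
\end{equation}

A {\it path} over $A$ is a matrix $\gamma\in\SL_r(A[u])$ with $\gamma(0)=1$,
and $\gamma(1)$ is its {\it endpoint}. Paths form a group $\Pp(A)$, and we put
$\Pp_0(A)=\Pp(A)\cap\Ll(A[u])$. Taking coefficients as new variables, one sees
that every element of $\Pp_0(A)$ is a specialization of a path over a
polynomial ring over $\ZZ$. Every liftable matrix $w(\xi)$ is the endpoint of a
liftable path: use $w(u\xi)w(0)^{-1}$ and the elementary generation of
$\SL_r(\ZZ)$.

\begin{lemma}\label{paths}
(a) A path over $A$ is liftable if it becomes liftable over a faithfully flat
ind-\'etale $A$-algebra.

(b) $\Pp(A)=\Pp_0(A)$ if $A$ is a filtered colimit of smooth $\ZZ$-algebras or
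of smooth $\FF_p$-algebras.

(c) $\Ll(A)$ is normal in $\SL_r(A)$ for every $A$.
\end{lemma}

\begin{proof}
Let $A=B/I$ with $B$ reduced, and let $\gamma\in\Pp(A)$. Suppose that $B'$ is an
\'etale $B$-algebra whose spectrum covers $\Spec A$, and that the image of
$\gamma$ in $\Pp(B'/IB')$ lifts to $\Pp(B')$. We claim that $\gamma$ lifts to
$\Pp(B)$. Adding a factor $B_g$ with a suitable $g\in I$ makes $B'$ faithfully
flat. Put $D=B\times_AB$. Milnor patching \cite[\S2]{Mi} along $\gamma$ gives a
projective $D[u]$-module. It is free modulo $u$ and free over
$(D\otimes_BB')[u]$, hence free by Lemma \ref{etale}. Therefore $\gamma$ lifts to
some $q\in\GL_r(B[u])$. The lift $q(u)q(0)^{-1}$ has determinant $1$ because $B$
is reduced. This proves the claim.

(a) We may assume that the given algebra is \'etale. Take for $B$ a polynomial
ring over $\ZZ$, lift the \'etale algebra to $B$ \cite[Tag 04D1]{St}, and apply
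the claim.

(b) We may assume that $A$ is smooth over $\ZZ$ or $\FF_p$. Take for $B$ a
polynomial ring over the same base. There is an \'etale $B$-algebra $B'$ with
$B'/IB'=A$ for which $B'\to A$ has a section \cite[Tag 07M7]{St}. By the claim
every path over $A$ lifts to $B$. It remains to lift matrices from
$\SL_r(\FF_p[X_1,\ldots,X_n])$ to $\ZZ[X_1,\ldots,X_n]$. Such a matrix defines a
projective module of rank $r$ and trivial determinant over a polynomial
extension of the one-dimensional ring $\ZZ\times_{\FF_p}\ZZ$. Over this
extension projective modules of rank $>1$ have a free summand of rank one
\cite{BR}. So the module is free and the matrix lifts to $\GL_r$. The
determinant of the lift can be $-1$ only when $p=2$, and then we change the
sign of a row.

(c) Conjugating a path over $\ZZ[X_1,\ldots,X_n]$ by the generic matrix gives a
path over the smooth algebra $\ZZ[\SL_r][X_1,\ldots,X_n]$. Apply (b) and
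specialize its endpoint.
\end{proof}

We put $\Kk(A)=\SL_r(A)/\Ll(A)$ and
$$
N\Kk(A)=\Ker\big(\Kk(A[t])\to\Kk(A)\big)=\Pp(A)/\Pp_0(A),
$$
where the paths are now written in the variable $t$. The next lemma is a
variant of the usual splitting of elementary matrices \cite{Su}.

\begin{lemma}\label{split}
Let $\Lambda\to\Lambda'$ be surjective modulo $a\in\Lambda$. Every
$\gamma\in\Pp_0(\Lambda'_a)$ can be written as $\gamma_0\gamma_1^{-1}$ with
$\gamma_0\in\Pp_0(\Lambda_a)$ and $\gamma_1\in\Pp_0(\Lambda')$.
\end{lemma}

\begin{proof}
Write $\gamma=w(\xi)$, where $w\in\Pp(\ZZ[X])$ for a tuple of variables $X$.
Choose $c$ so that $a^c\xi$ comes from $\Lambda'$. For large $M$ the path
$$
w(X/\alpha^c)^{-1}\,w(X/\alpha^c+\alpha^MZ)
$$
is defined over the polynomial ring $\ZZ[\alpha,X,Z]$. We can write
$\xi=\xi_0+a^M\zeta$ with $\xi_0$ over $\Lambda_a$ and $\zeta$ over $\Lambda'$.
Take $\gamma_0=w(\xi_0)$ and specialize $(\alpha,X,Z)$ to
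$(a,a^c\xi-a^{c+M}\zeta,\zeta)$.
\end{proof}

\section{Smooth case}

In this section and the next, $k$ is the strict henselization of a local ring
of $\ZZ$ (possibly $k=\overline\QQ$), and $m\geq1$ is invertible in $k$. Let
$\Aa$ be the class of semilocal $k$-algebras essentially of finite type. A pair
$(A,a)$ with $a\in A\in\Aa$ is {\it admissible} if $A_a$ is a localization of a
smooth $F$-algebra, where $F$ is the fraction field or the residue field of
$k$. We allow $A_a=0$. Both possible fields $F$ are perfect.

For an admissible pair, $A^h_a$ and $A[t]^h_a$ are filtered colimits of smooth
$F$-algebras of bounded dimension. The first is a retract of the second via
$t\mapsto0$. For a functor $\Phi$ with values in groups we put
$$
N\Phi(A,a)=\Ker\big(\Phi(A[t]^h_a)\to\Phi(A^h_a)\big).
$$
We study these groups by adapting the rigidity method of \cite{SV}; for
unoriented theories compare \cite{AD}. Unlike in the usual setting, the two
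sections below need not agree modulo $a$.

\begin{lemma}\label{curve}
Let $B$ be noetherian and henselian along $aB$, with $m\in B^*$. Assume that
$\Pic((B/a)[z])$ has no $m$-torsion. Let $C\to\Spec B[z]$ be affine, \'etale and
an isomorphism modulo $a$. Given $b\in B$, let $s_0,s_1$ be the sections of
$C/B$ lifting $z=0$ and $z=b$. Then there are an open subscheme $X\subset C$
containing $V(a)$, an integer $n\geq0$ and a function $f\in\Oo(X)$ such that:

(i) the zero schemes of $z$ and $z-b$ on $X$ are $s_0$ and $s_1$;

(ii) the zero locus of $(1-\lambda)z^{mn+1}+\lambda f$ in $X\times\AA^1$ is
proper over $B[\lambda]$;

(iii) on an open neighborhood of its zero locus, $f=(z-b)vg^m$ with $v$ a unit.
\end{lemma}

\begin{proof}
Every open set containing $V(a)$ contains both sections. The other components
of the zero schemes of $z$ and $z-b$ miss $V(a)$. So (i) holds after inverting
a function congruent to $1$ modulo $a$.

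By Zariski's main theorem $C$ is open in a scheme $C_1$ finite over $\PP^1_B$.
The maps $H^1(C_1,\Oo((l-1)s_0))\to H^1(C_1,\Oo(ls_0))$ are surjections of
finite $B$-modules, so they are bijective for large $l$. Then $\Oo(ls_0)$ has a
section that vanishes nowhere on $s_0$. Together with the canonical section it
defines $\rho:C_1\to\PP^1_B$ with $\rho^{-1}(\infty)=ls_0$. The fibers of $C$
over $\Spec B/a$ are affine lines on which $\rho$ is nonconstant. Hence the open
set $X\subset C$ where $\rho$ is quasi-finite contains $V(a)$. In the Stein
factorization $C_1\to\bar C\to\PP^1_B$ of $\rho$, the map $j:X\to\bar C$ is an
open immersion, and $\Oo(s_0)$ is ample on $\bar C$. Put
$C_\infty=\bar C\setminus X$.

Consider $\Oo(s_1-s_0)$ as an element of the group $\Pic(\bar C,C_\infty)$ of
line bundles trivialized on $C_\infty$. The Kummer sequence and proper base
change for henselian pairs \cite{Ga} give
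$$
\Pic(\bar C,C_\infty)/m\subset H^2(\bar C,j_!\mu_m)
=H^2_c(\AA^1_{B/a},\mu_m)=H^0(B/a,\ZZ/m).
$$
The image of a divisor in the last group is its degree on the fibers. Thus
$\Oo(s_1-s_0)=L^m$ for some $L\in\Pic(\bar C,C_\infty)$.

For large $n$ the trivialization of $L^{-1}(ns_0)$ on $C_\infty$ extends to a
global section $\sigma$. The product of $\sigma^m$ with the canonical section of
$\Oo(s_1)$ is a section $\sigma_1$ of $\Oo((mn+1)s_0)$. It agrees on $C_\infty$
with the canonical section $\sigma_0$. Trivialize this bundle over $X$ so that
$\sigma_0=z^{mn+1}$, and let $f=\sigma_1$. The section
$(1-\lambda)\sigma_0+\lambda\sigma_1$ has no zeros on $C_\infty\times\AA^1$,
which gives (ii).

In particular $Z=V(f)$ is proper over $B$, hence closed in $C$ and finite over
$B$. Since $L^m$ is trivial on $X$, the bundle $L$ is trivial on $\AA^1_{B/a}$.
By Nakayama's lemma it is trivial on $Z$, and then on a neighborhood of $Z$.
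This gives (iii).
\end{proof}

\begin{proposition}\label{stable}
Let $\Phi=E^{i,j}$ be a cohomology functor represented by a motivic spectrum
$E\in\SH(F)$.

(a) The group $N\Phi(A,a)$ is $m$-local for every admissible pair.

(b) Let a group $G$ of order $m$ act on a nonzero reduced $k$-algebra $A'$ that
is finite over $A=A'^G\in\Aa$. There is a nonzero $a_0\in A$, independent of
$\Phi$, with the following property. For every nonzero multiple $a$ of $a_0$,
the ring $A_a$ is a domain, the pairs $(A,a)$ and $(A',a)$ are admissible, and
$N\Phi(A,a)\to N\Phi(A',a)^G$ is bijective.
\end{proposition}

\begin{proof}
Let $\Sph$ be the sphere spectrum. For a finitely generated field $K/F$ we have
$\Sph^{0,0}(K)=\GW(K)$ \cite{Mo}. The ring $k$ contains a primitive third or
fourth root of unity, so $-1$ is a sum of two squares in $K$. Therefore the
ideal of elements of rank zero in $\GW(K)$ is killed by $4$. It is a nil ideal,
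because $(\langle c\rangle-1)^2=-2(\langle c\rangle-1)$. Moreover
$m_\epsilon=\sum_{l=0}^{m-1}\langle(-1)^l\rangle$ is divisible by $m$ in
$\GW(F)$. Indeed, $m_\epsilon-m$ is killed by $4$, and it vanishes for even $m$
since then $\sqrt{-1}\in k$.

Let $f$ be a function on an essentially smooth $F$-scheme $U$, with zeros inside
a closed subset $Z$. Its Thom class $\thom(f)\in\Sph^{2,1}_Z(U)$ is the boundary
of the symbol $[f]\in\Sph^{1,1}(U\setminus Z)$. On $\GG_m\times\GG_m$ we have the
Milnor--Witt relation $[xy^m]=[x]+\langle x\rangle m_\epsilon[y]$ \cite{Mo}. So,
whenever the zeros of $f_1g$ lie in $Z$,
\begin{equation}\label{thom}
\thom(f_1g^m)\equiv\thom(f_1)\pmod{m\,\Sph^{2,1}_Z(U)}.
\end{equation}

(a) Apply Lemma \ref{curve} with $B=A[t]^h$ and $b=t$. Its hypothesis on
$\Pic((A/a)[t,z])$ follows from $\Pic(A/a)=0$ and the homotopy invariance of
$H^1_{\text{\'et}}(-,\mu_m)$. Given $C$, put $Y=\Spec B_a$, and let
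$\pi:X_a\to Y$ be the projection. The form $dz$ trivializes $\Omega_\pi$, so
$\pi^!\simeq\Sigma^{2,1}\pi^*$. For a closed $Z\subset X_a$ that is proper over
$Y$ this gives the usual transfer
$$
\Tr:E_Z^{i+2,j+1}(X_a)\to E^{i,j}(Y)
$$
(see \cite{DJK}). It commutes with base change and with enlarging $Z$. When $Z$
is a section it is inverse to the Thom isomorphism. By (ii) and homotopy
invariance, every $\alpha\in\Phi(X_a)$ satisfies
$$
\Tr\big(\alpha\cdot\thom(z^{mn+1})\big)=\Tr\big(\alpha\cdot\thom(f)\big).
$$
By (iii), \eqref{thom} and excision there are classes $\omega_0,\omega_1$ with
proper supports such that
$$
\thom(z^{mn+1})=\thom(z)+m\omega_0,\qquad\thom(f)=\thom((z-b)v)+m\omega_1.
$$
If $s_1^*\alpha=0$, then $\alpha\cdot\thom((z-b)v)=0$ by purity. Therefore
\begin{equation}\label{rigid}
s_0^*\alpha=m\beta(\alpha)\quad\text{whenever }s_1^*\alpha=0,
\end{equation}
where $\beta(\alpha)=\Tr(\alpha\omega_1)-\Tr(\alpha\omega_0)$ is additive in
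$\alpha$.

Now let $x\in N\Phi(A,a)$. It comes from a class $\tilde x$ on $C_0[1/a]$ for an
affine \'etale neighborhood $C_0$ of $V(a)$ in $\AA^1_A$. Take
$C=C_0\otimes_AB$. Then $s_1^*\tilde x=x$, and $s_0^*\tilde x=0$ because $x$
vanishes at $t=0$. Applying \eqref{rigid} to $\alpha=\pi^*x-\tilde x$, we get
$x=m\beta(\alpha)$. As $N\Phi(A,a)$ is a direct summand of $\Phi(Y)$, it is
$m$-divisible. If $mx=0$, we can choose $C_0$ so that $m\tilde x=0$. Then
$x=\beta(m\alpha)=0$.

(b) Choose $a_0\ne0$ so that $(A,a_0)$ is admissible, $A_{a_0}$ is a domain and
$A'_{a_0}$ is \'etale over it. The group $G$ permutes the components of
$\Spec A'_{a_0}$ transitively. We may replace this scheme by one component and
$G$ by the Galois group $\Gamma$ of that component. Let $q$ be the resulting
Galois cover; its degree $d$ divides $m$. The finite \'etale transfer satisfies
$$
q^*q_*=\sum_{\sigma\in\Gamma}\sigma^*,\qquad q_*q^*=\chi\cdot(-),\qquad
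\chi=q_*(1)\in\Sph^{0,0}(A_{a_0}),
$$
and these formulas persist after base change. We have $q^*\chi=d$. So $\chi-d$
has rank zero at the generic point and is nilpotent there. After replacing
$a_0$ by a multiple, $\chi-d$ is nilpotent. By (a), both $d$ and $\chi$ then act
invertibly on the groups in question. Hence $q^*$ is injective and maps onto
the invariants.
\end{proof}

For a ring $T$ let $\Pi_j(T)$ be the $j$th homotopy group of the simplicial
group $\SL_r(T[\Delta^\bullet])$. Thus $\Pi_0(T)$ is $\SL_r(T)$ modulo the
endpoints of paths. A {\it loop} is a path with endpoint $1$. The abelian group
$\Pi_1(T)$ is the group of loops, where two loops are identified if they are the
values at $v=0$ and $v=1$ of a loop over $T[v]$.

The passage from spectra to spaces in the next proof is the one used by Mattis
\cite{Ma} for rational \'etale descent.

\begin{corollary}\label{unstable}
Both assertions of Proposition \ref{stable} hold for $\Phi=\Pi_j$, $j\geq0$.
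\end{corollary}

\begin{proof}
Let $\mathcal X$ be the motivic localization of $B\SL_r$ over $F$. By
\cite[Corollary 2.2.2, Theorem 2.3.5 and \S3.3]{AHW},
$\Pi_j(T)=\pi_{j+1}\Map(\Spec T,\mathcal X)$ for smooth $F$-algebras $T$. We
extend both sides to filtered colimits.

Recall that the {\it $2$-effective} pointed motivic spaces are generated by the
spaces $\GG_m^{\wedge2}\wedge Y_+$, $Y$ smooth, under colimits and cofiber
extensions. The space $\mathcal X$ is simply connected. It is $2$-effective
because $B\SL_1$ is a point and, for $l\geq2$, the cofiber of
$B\SL_{l-1}\to B\SL_l$ is the Thom space of the universal bundle of rank $l$.
This Thom space is a colimit of the spaces
$(\PP^1)^{\wedge l}\wedge(\SL_l^{\times n})_+$.

We now use a theorem of Asok, Bachmann and Hopkins \cite{ABH}, in the form
\cite[Proposition 2.14]{Ma}. Over a perfect field, a nilpotent $2$-effective
motivic space is the limit of a tower with $\mathcal X_0=*$ and fiber sequences
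$$
\mathcal X_{n+1}\to\mathcal X_n\to\mathcal Y_n=\Omega^\infty E_n,\qquad
E_n\in\SH(F),
$$
where the connectivity of $\mathcal Y_n$ tends to infinity. Nisnevich
cohomological dimension is bounded by Krull dimension. So on our rings each
homotopy group of the mapping space into $\mathcal X$ is attained at a finite
stage.

Write $N\pi_j\mathcal Z$ for $N\Phi(A,a)$ with $\Phi=\pi_j\Map(-,\mathcal Z)$.
Kernels of compatible retractions preserve exactness. For $j\geq1$ we therefore
have exact sequences of groups
$$
N\pi_{j+1}\mathcal X_n\to N\pi_{j+1}\mathcal Y_n\to N\pi_j\mathcal X_{n+1}\to
N\pi_j\mathcal X_n\to N\pi_j\mathcal Y_n,
$$
in which the second map has central image. Induction on $n$ and Proposition
\ref{stable}(a) show that all these groups are $m$-local. Consequently the
sequences for $(A',a)$ remain exact on $G$-invariants. Assertion (b) follows by
induction from Proposition \ref{stable}(b) and the five lemma.
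\end{proof}

\section{Singular case}

The groups of the previous section measure the difference between $N\Kk(A)$ and
$N\Kk(A/a)$, whatever the singularities of $A$ along $V(a)$. We recall that for
any ring $\Lambda$ and any $a\in\Lambda$ the square
\begin{equation}\label{square}
\begin{CD}
\Lambda@>>>\Lambda^h\\
@VVV@VVV\\
\Lambda_a@>>>\Lambda^h_a
\end{CD}
\end{equation}
is Cartesian and remains so after tensoring with a flat $\Lambda$-module. Also,
$\Lambda\to\Lambda_a\times\Lambda^h$ is faithfully flat and ind-\'etale.

\begin{proposition}\label{mv}
For an admissible pair $(A,a)$ there is a natural exact sequence of groups
$$
N\Pi_1(A,a)\xrightarrow{\ \partial\ }N\Kk(A)\longrightarrow N\Kk(A/a)
\xrightarrow{\ \delta\ }N\Pi_0(A,a),
$$
and the image of $\partial$ is central.
\end{proposition}

\begin{proof}
Let $\Lambda$ be $A$ or $A[t]$, and put $T=\Lambda^h_a$. By Lemma \ref{paths}(b),
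all paths over $\Lambda_a$, $T$ and $T[v]$ are liftable. Let $\Gamma$ be the group
of pairs $(\gamma_0,\gamma_1)\in\Pp_0(\Lambda_a)\times\Pp_0(\Lambda^h)$ whose
endpoints agree over $T$. By \eqref{square} the endpoints define a homomorphism
$\varepsilon:\Gamma\to\Kk(\Lambda)$. The class of the loop
$\gamma_0\gamma_1^{-1}$ defines a map $\ell:\Gamma\to\Pi_1(T)$. Conjugation by a
path $\gamma$ does not change the class of a loop, as the homotopy $\gamma(uv)$
shows. Hence $\ell$ is a homomorphism. It is onto by Lemma \ref{split}.

We show that $\varepsilon$ factors through $\ell$. Suppose that two pairs give
the same loop. Then $\gamma_0^{-1}\gamma_0'$ and $\gamma_1^{-1}\gamma_1'$ glue to
a path over $\Lambda$, which is liftable by Lemma \ref{paths}(a). So
$\varepsilon$ depends only on the loop. Next let $H$ be a loop over $T[v]$.
Lemma \ref{split} for $\Lambda[v]\to\Lambda^h[v]$ gives $H=H_0H_1^{-1}$, and the
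endpoints of $H_0$ and $H_1$ glue to $\kappa(v)\in\SL_r(\Lambda[v])$. The path
$\kappa(v)\kappa(0)^{-1}$ is liftable over $\Lambda_a$ and over $\Lambda^h$, hence
over $\Lambda$. So $\kappa(0)=\kappa(1)$ in $\Kk(\Lambda)$. We obtain a natural
homomorphism $\partial:\Pi_1(T)\to\Kk(\Lambda)$. By naturality it restricts to the
map in the statement.

From now on $\Lambda=A[t]$. Conjugation by $\lambda(t)\in\Pp(A)$ preserves
$\Gamma$ by Lemma \ref{paths}(c). It does not change $\ell$, by the homotopy
$\lambda(tv)$. This proves centrality.

The image of $\partial$ dies modulo $a$, since $\gamma_1(1)\in\Ll(\Lambda^h)$.
Conversely, let $\kappa(t)\in\Pp(A)$ be liftable modulo $a$. By \eqref{rad} it is
the endpoint of some $\gamma_1\in\Pp_0(\Lambda^h)$. For
$x=\ell(\kappa(ut),\gamma_1)$ we have $\partial x=\kappa$. Subtracting from $x$
its value at $t=0$ puts $x$ in $N\Pi_1(A,a)$ without changing $\partial x$.

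To define $\delta$, lift $\bar\kappa\in\Pp(A/a)$ to
$\hat\kappa\in\SL_r(\Lambda^h)$ and take its class in $\Pi_0(T)$. By \eqref{rad}
this gives a well-defined homomorphism from $N\Kk(A/a)$ to $N\Pi_0(A,a)$. It
kills the image of $N\Kk(A)$, because $\kappa(t)$ is the endpoint of
$\kappa(ut)$. Suppose that $\delta\bar\kappa=1$. By Lemma \ref{split},
$\hat\kappa=\gamma_0(1)\gamma_1(1)^{-1}$ over $T$, with
$\gamma_0\in\Pp_0(\Lambda_a)$ and $\gamma_1\in\Pp_0(\Lambda^h)$. Then $\gamma_0(1)$
and $\hat\kappa\gamma_1(1)$ glue to $\kappa\in\SL_r(\Lambda)$, and
$\kappa(t)\kappa(0)^{-1}$ lifts the class of $\bar\kappa$.
\end{proof}

Nilpotence of unstable $K_1$ for $r\geq3$ is due to Bak \cite{Ba}. What matters
in the next statement is the existence and uniqueness of roots.

\begin{corollary}\label{local}
The group $N\Kk(A)$ is $m$-local for every $A\in\Aa$.
\end{corollary}

\begin{proof}
Every nonzero ideal $I\subset A$ contains some $a\ne0$ with $(A,a)$ admissible.
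Indeed, a nonzero nilpotent element will do. If $I$ has none, then $A_b$ is
nonzero and reduced for $0\ne b\in I$, and generic smoothness gives a suitable
multiple of $b$. Proposition \ref{mv} and noetherian induction now show that
$N\Kk(A)$ is nilpotent.

We prove the following, again by noetherian induction. \emph{Let
$\lambda\in N\Kk(A)$ and let $I$ be an ideal. Every $m$th root $\kappa$ of the
image of $\lambda$ in $N\Kk(A/I)$ lifts to an $m$th root of $\lambda$.} We may
assume $I\ne0$; choose $a\in I$ as above. By induction $\kappa$ lifts to an $m$th
root $\kappa_1$ of the image of $\lambda$ in $N\Kk(A/a)$. Then
$(\delta\kappa_1)^m=1$, so $\delta\kappa_1=1$ by Corollary \ref{unstable}. Lift
$\kappa_1$ to $\mu\in N\Kk(A)$. We have $\mu^{-m}\lambda=\partial x$ for some $x$.
By centrality, $\mu\cdot\partial(x/m)$ is the required root.

The case $I=A$ shows that $N\Kk(A)$ is $m$-divisible. Finally write $A=B/I$,
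where $B\in\Aa$ is a localization of a polynomial ring over $k$. By Lemma
\ref{paths}(b) we have $N\Kk(B)=1$. Every $m$th root of $1$ in $N\Kk(A)$ lifts to
$N\Kk(B)$, and so is trivial.
\end{proof}

\section{Equivariant case}

We can now carry out the averaging.

\begin{theorem}\label{main}
Let a finite group $G$ act on a ring $S$ in which $|G|$ is invertible, and put
$R=S^G$. A projective $R[t_1,\ldots,t_n]$-module $P$ is extended from $R$ if and
only if $P\otimes_RS$ is extended from $S$.
\end{theorem}

\begin{proof}
Only sufficiency needs proof, and by induction we may take $n=1$. Put $m=|G|$.
Invariants commute with base change on $R$ and preserve surjections. The
hypothesis descends to a finitely generated $G$-stable $\ZZ[1/m]$-subalgebra of
$S$. So we may assume that $R$ is of finite type over $\ZZ[1/m]$ and that $S$ is
finite over $R$. By Quillen patching and Lemma \ref{etale} we may replace $R$ by
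a local ring of $R\otimes k$, for a ring $k$ as in Section 3. Thus $R$ is local,
$R,S\in\Aa$, and $P\otimes_RS$ is free, say of rank $r$.

Fix a basis $\theta_0$ of $P/tP$. Choose a generator $\omega$ of
$\det P\otimes_RS$ that specializes to $\det\theta_0$ at $t=0$. The cocycle
$\sigma\omega/\omega$ takes values in $1+t\cdot\operatorname{nil}(S)[t]$, which is
an $m$-local group. We may therefore assume that $\omega$ is invariant. Then it
generates $\det P$. This settles the case $r\leq1$, so let $r\geq2$.

For an $R$-algebra $B$, call a basis of $P\otimes_RB$ a {\it frame over $B$} if
its determinant is $\omega$ and its value at $t=0$ is $\theta_0$. A frame exists
whenever $P\otimes_RB$ is free. We write $\theta^{-1}\varphi$ for the transition
matrix between two bases. For two frames over $B$ it lies in $\Pp(B)$.

Choose a frame $\varphi$ over $S$. By Corollary \ref{local}, $H^1(G,N\Kk(S))$ is
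trivial. After changing $\varphi$ we thus have
\begin{equation}\label{cocycle}
\varphi^{-1}\sigma(\varphi)\in\Pp_0(S)\qquad\text{for all }\sigma\in G.
\end{equation}
We prove the following by noetherian induction on the $G$-stable ideals
$I\subset S$. \emph{If $B'=S/I$ and $B=B'^G$, then there is a frame $\theta$ over
$B$ with $\theta^{-1}\varphi\in\Pp_0(B')$.} The case $I=0$ gives the theorem, and
the case $I=S$ is trivial.

If $B'$ is not reduced, lift to $B$ the frame over $B_{\rm red}$ given by
induction, and use \eqref{rad}. So let $B'$ be reduced and nonzero. Choose
$0\ne a\in B$ as in Proposition \ref{stable}(b) and Corollary \ref{unstable}.
Projective modules over $K[t]$ are free for a field $K$. After passing to a
multiple of $a$ we therefore also have a frame $\theta_a$ over $B_a$. By
induction there is a frame $\bar\theta$ over $B/a$ with
$\bar\theta^{-1}\varphi\in\Pp_0(B'/a)$.

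First we construct a frame over $B$. Lift $\bar\theta$ to a basis $\theta^h$ of
$P\otimes_{R[t]}B[t]^h$, with determinant $\omega$ and value $\theta_0$ at $t=0$.
The matrix $g=\theta_a^{-1}\theta^h$ defines an element of $N\Pi_0(B,a)$. Over
$B'[t]^h_a$ we have
$$
g=(\theta_a^{-1}\varphi)\cdot(\varphi^{-1}\theta^h).
$$
The first factor comes from $\Pp(B'_a)$, so it is the endpoint of a path. The
second lies in $\Ll(B'[t]^h)$ by \eqref{rad}. Hence $g$ is trivial in
$N\Pi_0(B',a)$. By Corollary \ref{unstable} it is already trivial in
$N\Pi_0(B,a)$. Lemma \ref{split} gives $g=\gamma_0(1)\gamma_1(1)^{-1}$ with
$\gamma_0\in\Pp_0(B_a[t])$ and $\gamma_1\in\Pp_0(B[t]^h)$. By \eqref{square}, the
bases $\theta_a\gamma_0(1)$ and $\theta^h\gamma_1(1)$ glue to a basis $\theta$ of
$P\otimes_RB$. Multiplying it by a matrix in $\SL_r(B)$ makes it a frame. This
matrix is liftable because $B$ is local. Modulo $a$, the frames $\theta$ and
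$\bar\theta$ thus differ by a liftable matrix.

It remains to correct $\theta$. Let $\kappa\in N\Kk(B')$ be the class of
$\theta^{-1}\varphi$. It is $G$-invariant by \eqref{cocycle}, and it is trivial
modulo $a$. By Proposition \ref{mv}, $\kappa=\partial x$ with
$x\in N\Pi_1(B',a)$. Put
$$
y=\frac1m\sum_{\sigma\in G}\sigma x.
$$
Then $(\partial y)^m=\kappa^m$, so $\partial y=\kappa$ by Corollary \ref{local}. By
Corollary \ref{unstable} the invariant element $y$ comes from $N\Pi_1(B,a)$.
Hence $\kappa$ is the image of the class of some $\lambda\in\Pp(B)$. The frame
$\theta\lambda$ has the required property.
\end{proof}

\begin{corollary}\label{free}
(a) Suppose that a ring $A$ is \'etale locally of the form $S^G$, where
$|G|\in S^*$ and $S$ is either a regular ring containing a field or a smooth
$\ZZ$-algebra. Then all projective $A[t_1,\ldots,t_n]$-modules are extended from
$A$.

(b) Let $D$ be a field or a principal ideal domain, and let
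$G\subset\GL_n(D)$ be finite with $|G|\in D^*$. Then all projective
$D[x_1,\ldots,x_n]^G$-modules are free.

(c) Let $H$ be an affine group scheme of finite type over a field $K$. Assume
that $H^\circ$ is of multiplicative type and that the order of $H/H^\circ$ is
invertible in $K$. Then all projective $K[V]^H$-modules are free, for every
finite-dimensional representation $V$. In positive characteristic this applies
to every linearly reductive $H$.
\end{corollary}

\begin{proof}
(a) The assertion holds for $S$ by the theorems of Lindel and Popescu
\cite{Li,Po}. Apply Theorem \ref{main}, and then Lemma \ref{etale} one variable
at a time.

(b) Let $R$ be the ring of invariants. By the Quillen--Suslin theorem and Theorem
\ref{main}, all projective $R[t]$-modules are extended. We finish with the
Swan--Weibel homotopy. Extend a projective $R$-module along the map $R\to R[t]$
that multiplies elements of degree $i$ by $t^i$. The fiber at $t=1$ is the given
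module. The fiber at $t=0$ comes from $D$ and is free.

(c) As in (b), it is enough to show that projective $K[V]^H[t]$-modules are
extended. By Lemma \ref{etale} we may assume that $K$ is separably closed. Then
$H^\circ$ is diagonalizable and $G=H/H^\circ$ is constant. The ring
$S=K[V]^{H^\circ}$ is a normal affine monoid ring, so projective $S[t]$-modules
are free \cite{Gu}. Apply Theorem \ref{main} to $K[V]^H=S^G$. The last assertion
is Nagata's description of linearly reductive groups \cite[IV, \S3, 3.6]{DG}.
\end{proof}

\begin{example}
The hypothesis on $|G|$ cannot be dropped from Theorem \ref{main}. Let $K$ be a
field of characteristic $p$ and let $S=K[x,y]/(xy,y^2)$. The automorphism
$x\mapsto x+y$, $y\mapsto y$ generates a group $G$ of order $p$. It sends $f(x)$
to $f(x)+f'(0)y$, so $S^G=K[x^2,x^3]\oplus Ky$. All projective $S[t]$-modules are
free, since $S_{\rm red}=K[x]$. But $(S^G)_{\rm red}$ is the cusp, which is not
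seminormal. Hence $S^G[t]$ has a line bundle that is not extended.
\end{example}

\begin{thebibliography}{CHWW}

\bibitem[ABH]{ABH}
A. Asok, T. Bachmann, M. J. Hopkins, {\em On $\PP^1$-stabilization in unstable
motivic homotopy theory}, arXiv:2306.04631.

\bibitem[AD]{AD}
A. Ananyevskiy, A. Druzhinin, {\em Rigidity for linear framed presheaves and
generalized motivic cohomology theories}, Adv. Math. {\bf 333} (2018), 423--462.

\bibitem[AHW]{AHW}
A. Asok, M. Hoyois, M. Wendt, {\em Affine representability results in
$\AA^1$-homotopy theory II: principal bundles and homogeneous spaces}, Geom.
Topol. {\bf 22} (2018), 1181--1225.

\bibitem[An]{An}
D. F. Anderson, {\em Projective modules over subrings of $k[X,Y]$}, Trans. Amer.
Math. Soc. {\bf 240} (1978), 317--328.

\bibitem[Ba]{Ba}
A. Bak, {\em Nonabelian $K$-theory: the nilpotent class of $K_1$ and general
stability}, $K$-Theory {\bf 4} (1991), 363--397.

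\bibitem[BR]{BR}
S. M. Bhatwadekar, A. Roy, {\em Some theorems about projective modules over
polynomial rings}, J. Algebra {\bf 86} (1984), 150--158.

\bibitem[CF]{CF}
K. \v Cesnavi\v cius, R. Fedorov, {\em Unramified Grothendieck--Serre for
isotropic groups}, arXiv:2311.08660.

\bibitem[CHWW]{CHWW}
G. Corti\~nas, C. Haesemeyer, M. E. Walker, C. Weibel, {\em Bass' $NK$ groups and
$cdh$-fibrant Hochschild homology}, Invent. Math. {\bf 181} (2010), 421--448.

\bibitem[DB]{DB}
P. Du Bois, {\em Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere},
Bull. Soc. Math. France {\bf 109} (1981), 41--81.

\bibitem[DG]{DG}
M. Demazure, P. Gabriel, {\em Groupes alg\'ebriques I}, Masson, 1970.

\bibitem[DJK]{DJK}
F. D\'eglise, F. Jin, A. A. Khan, {\em Fundamental classes in motivic homotopy
theory}, J. Eur. Math. Soc. {\bf 23} (2021), 3935--3993.

\bibitem[Ga]{Ga}
O. Gabber, {\em Affine analog of the proper base change theorem}, Israel J. Math.
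{\bf 87} (1994), 325--335.

\bibitem[Gu]{Gu}
J. Gubeladze, {\em Anderson's conjecture and the maximal monoid class over which
projective modules are free}, Math. USSR Sbornik {\bf 63} (1989), 165--180.

\bibitem[HMR]{HMR}
P. Hilton, G. Mislin, J. Roitberg, {\em Localization of nilpotent groups and
spaces}, North-Holland, 1975.

\bibitem[Ho]{Ho}
M. P. Holland, {\em $K$-theory of endomorphism rings and of rings of invariants},
J. Algebra {\bf 191} (1997), 668--685.

\bibitem[Ka]{Ka}
M.-C. Kang, {\em Picard groups of some rings of invariants}, J. Algebra {\bf 58}
(1979), 455--461.

\bibitem[La]{La}
T. Y. Lam, {\em Serre's problem on projective modules}, Springer, 2006.

\bibitem[Li]{Li}
H. Lindel, {\em On the Bass--Quillen conjecture concerning projective modules
over polynomial rings}, Invent. Math. {\bf 65} (1981), 319--323.

\bibitem[Lo]{Lo}
M. Lorenz, {\em Picard groups of multiplicative invariants}, Comment. Math. Helv.
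{\bf 72} (1997), 389--399.

\bibitem[Ma]{Ma}
K. Mattis, {\em Unstable \'etale motives}, arXiv:2507.20320.

\bibitem[Mi]{Mi}
J. Milnor, {\em Introduction to algebraic $K$-theory}, Princeton University
Press, 1971.

\bibitem[Mo]{Mo}
F. Morel, {\em $\AA^1$-algebraic topology over a field}, Lecture Notes in Math.
{\bf 2052}, Springer, 2012.

\bibitem[Po]{Po}
D. Popescu, {\em Polynomial rings and their projective modules}, Nagoya Math. J.
{\bf 113} (1989), 121--128.

\bibitem[Q]{Q}
D. Quillen, {\em Projective modules over polynomial rings}, Invent. Math.
{\bf 36} (1976), 167--171.

\bibitem[SS]{SS}
M. Satriano, W. Shen, {\em $K$-regularity for finite quotient singularities},
arXiv:2609.21043.

\bibitem[St]{St}
{\em The Stacks Project}, https://stacks.math.columbia.edu.

\bibitem[Su]{Su}
A. A. Suslin, {\em On the structure of the special linear group over polynomial
rings}, Math. USSR Izv. {\bf 11} (1977), 221--238.

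\bibitem[SV]{SV}
A. Suslin, V. Voevodsky, {\em Singular homology of abstract algebraic varieties},
Invent. Math. {\bf 123} (1996), 61--94.

\bibitem[W]{W}
C. Weibel, {\em Mayer--Vietoris sequences and module structures on $NK_*$},
Lecture Notes in Math. {\bf 854}, Springer, 1981, 466--493.

\end{thebibliography}
\end{document}
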